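\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem*{theo*}{Theorem}
\theoremstyle{definition}
\newtheorem{rema}[subsection]{Remark}
\numberwithin{equation}{subsection}

\def\C{\mathbf C}\def\Q{\mathbf Q}\def\R{\mathbf R}\def\Z{\mathbf Z}\def\P{\mathbf P}
\def\gm{\mathbf G_{\mathrm m}}
\def\an{{\mathrm{an}}}\def\bad{{\mathrm{bad}}}
\def\norm#1{\left\|#1\right\|}
\def\dist#1{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\divi}{div}
\let\bar\overline \let\eps\varepsilon \let\phi\varphi
\let\leq\leqslant \let\geq\geqslant

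\title[Small specializations and bad reduction]{Specializations of small height in families of abelian varieties with bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zhang conjectured that a non-torsion section of a non-isotrivial one-parameter family of generically simple abelian varieties of dimension at least two has only finitely many specializations of small N\'eron--Tate height. We prove this, in every dimension and with no hypothesis on endomorphisms, whenever the canonical measure of the section at some finite place charges the locus of bad reduction. This happens, for instance, if the limit of the section in a semi-abelian fibre is $p$-adically unbounded. The main case is that of total degeneration. There the proof uses a rational osculating hyperplane of the tropicalized section and a zero estimate that takes geometric heights into account.
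\end{abstract}

\maketitle

\section*{Introduction}

This article is concerned with points of small height on an abelian variety that moves in a one-parameter family.

Let $K$ be a number field, $S$ a smooth geometrically connected curve over $K$, and $\pi:A\to S$ an abelian scheme of relative dimension $g$. A relatively ample, symmetric and rigidified line bundle $L$ on $A$ defines a N\'eron--Tate height $\hat h$ on each fibre. We call a section $P\in A(S)$ \emph{generating} if its multiples are Zariski dense in the generic fibre. When that fibre is geometrically simple, this only means that $P$ is not torsion.

Suppose that $g\geq2$ and that $P$ is generating. One expects $\hat h(P(s))$ to be bounded away from zero outside a finite subset of $S(\bar K)$. For non-isotrivial simple families this is the basic form of a conjecture of Zhang (\cite[\S4]{zhang}, \cite[Conjecture 1.5]{dm}). In general it is the case of curves in the relative Bogomolov conjecture of Dimitrov, Gao and Habegger \cite{dgh}.

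Let $v$ be a finite place of $K$. The canonical metrics of the fibres give a metric on $P^*L$. Its curvature is a positive measure $\mu_v$ on the Berkovich curve $S_v^\an$, called the \emph{canonical measure} of $P$. Let $S_v^\bad\subset S_v^\an$ be the open set of points at which the fibre of $A$ does not have potentially good reduction. We say that $P$ is \emph{degenerate at $v$} if $\mu_v(S_v^\bad)>0$. Proposition~\ref{prop:cases} below makes this condition explicit.

\begin{theo*}
Let $A\to S$ be an abelian scheme of relative dimension $g\geq2$ and let $P$ be a generating section. In each of the following situations there is $\eps>0$ such that the set
\[ \{s\in S(\bar K)\ ;\ \hat h(P(s))<\eps\} \]
is finite.

{\normalfont\bfseries\medskip\noindent a) Degenerate sections:}
$P$ is degenerate at some finite place of $K$.

{\normalfont\bfseries\medskip\noindent b) Unbounded limit in a semi-abelian fibre:}
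at some $K$-point $s_0$ of the smooth compactification of $S$, the scheme $A$ extends to a semi-abelian scheme with fibre $G$, the section $P$ extends too, and for some finite place $v$ the multiples of $P(s_0)$ are not relatively compact in $G_v^\an$.

{\normalfont\bfseries\medskip\noindent c) Families with bad reduction:}
for some finite place $v$, none of the fibres $A_s$, $s\in S(\bar K_v)$, has potentially good reduction.
\end{theo*}

Items b) and c) are consequences of a). If $G=\gm^g$, the condition in b) says that some coordinate of $P(s_0)$ is not an algebraic unit. Over $\Q$, it then says only that $P(s_0)$ is not torsion. The theorem is false for $g=1$, since a non-torsion section of a non-isotrivial elliptic surface has infinitely many torsion values.

The theorem does not settle the whole conjecture. It reduces it to sections whose canonical measure, at every finite place, is a finite sum of point masses at points of potentially good reduction. We prove nothing about those sections.

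For a fixed abelian variety, the Bogomolov conjecture is the theorem of Ullmo and Zhang. Chambert-Loir \cite{acl} formulated it for semi-abelian varieties and proved it, together with equidistribution, in the almost split case. The general semi-abelian statements are due to David and Philippon \cite{dp00} and to K\"uhne \cite{kuhne22}.

In families, the analogue for torsion points is known by the work of Masser and Zannier \cite{mz} and of Gao and Habegger \cite{gh}. For small points, DeMarco and Mavraki \cite{dm} proved Zhang's statement for products of elliptic surfaces. K\"uhne \cite{kuhne23} proved the relative conjecture for products of elliptic families over any base, and Nguyen-Dang \cite{nd} has carried such results over to toric extensions. The proofs in \cite{dm,kuhne23} compare the measures attached to different factors. As K\"uhne points out, they break down for simple families, and the method of Ullmo and Zhang is not available either, because points of different fibres cannot be subtracted.

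Our hypothesis has a counterpart over function fields. Gubler \cite{gubler07} proved the geometric Bogomolov conjecture in the presence of a totally degenerate place, and Yamaki \cite{yamaki} reduced it to nowhere degenerate abelian varieties. Both use the difference morphism.

Our proof distinguishes two cases.
\begin{itemize}
\item Suppose that $\mu_v$ has an atom in $S_v^\bad$, or charges an annulus over which the degeneration is only partial. Then the multiples of $P$ stay in a thin subgroup. This contradicts the equidistribution theorem of Yuan and Zhang \cite{yz} rather quickly.
\item Suppose that $\mu_v$ charges a totally degenerate annulus. Then the multiples of $P$ may well be equidistributed. However, the tropicalization of $P$ is a rational curve in $\R^g$ defined over $\Q$, so it has \emph{rational} osculating hyperplanes. Hence $P,2P,\dots,RP$ all stay close to one real subtorus, on a set of measure about $R^{-1/g}$. We turn this into an auxiliary section that vanishes to high order along these $R$ curves. The exponent $1/g$ is exactly the one at which the usual zero estimates stop giving a contradiction. We gain a power of $R$ from the fact that the curve $nP$ has degree about $n^2$.
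\end{itemize}
The general shape of the second argument is that of a transcendence proof, as in \cite{dp98}. It borrows Bost's slope inequalities \cite{bost} and the translation argument of Masser and W\"ustholz \cite{mw}.

\bigskip

Here is the plan. In \S\,\ref{sect:prelim} we collect what we need from Arakelov geometry. In \S\,\ref{sect:measure} we compute the canonical measure at a finite place. In \S\,\ref{sect:example} we deduce b) and c) from a) and give an example. Atoms and partial degeneration are treated in \S\,\ref{sect:equi}, the zero estimate is proved in \S\,\ref{sect:zero}, and \S\,\ref{sect:total} settles total degeneration.

\section{Preliminaries from Arakelov geometry}\label{sect:prelim}

\subsection{Conventions}
The absolute value at a place $w$ of a number field $K'$ extends the usual one on $\Q$ and has weight $n_w=[K'_w:\Q_w]/[K':\Q]$. Heights and slopes are absolute. Tensor products of line bundles are written additively. We put $M=P^*L$ and keep the same letter for $\pi^*M$.

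After removing a point, we assume that $S$ is affine, and we write $\bar S$ for its smooth compactification. A sequence of points is \emph{generic} if every proper closed subset contains only finitely many of its terms.

\subsection{Adelic line bundles}\label{ss:yz}
By \cite[\S6.1]{yz}, the canonical metrics of the fibres make $L$ into a nef adelic line bundle $\bar L$ on the quasi-projective variety $A$. Hence $\bar M=P^*\bar L$ is nef on $S$, and its height function is $s\mapsto\hat h(P(s))$; see also \cite{carney}.

The geometric degree $\deg M$ is the N\'eron--Tate height of $P$ over the function field $\bar\Q(S)$. It is also the total mass of the measure $\mu_v=c_1(\bar M)_v$ of \cite{acl06,cld}; see \cite[\S5.4]{yz}.

Let $\bar D$ be a nef adelic line bundle on a quasi-projective $K$-variety $X$ of dimension $d$. We use two results of Yuan and Zhang.
\begin{itemize}
\item \emph{Hilbert--Samuel formula} \cite[Theorem 5.2.2]{yz}. The logarithm of the number of sections of $a\bar D$ whose norm is everywhere at most $1$ equals $(\bar D^{d+1}+o(1))\,a^{d+1}/(d+1)!$ as $a\to\infty$.
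\item \emph{Equidistribution} \cite[Theorems 5.3.3 and 5.4.3]{yz}. Suppose that $\bar D$ has positive geometric degree. Then the Galois orbits of any generic sequence whose $\bar D$-heights tend to $0$ converge vaguely on $X_v^\an$ to the probability measure proportional to $c_1(\bar D)_v^d$.
\end{itemize}
For an integer $B\geq1$, the geometric degree of $\bar L+B\bar M$ on $A$ is at least $(g+1)B\,d_L\deg M$, where $d_L$ is the degree of $L$ on a fibre.

\subsection{A geometric model}\label{ss:model}
Embed $A_{\bar\Q}$ in some $\P^N\times S$ by a power of $L$. Resolve its closure in $\P^N\times\bar S$ by blowing up over $\bar S\setminus S$. This gives a smooth projective variety $\mathscr X$, a morphism $\pi:\mathscr X\to\bar S$, and a very ample divisor $H$ on $\mathscr X$ whose restriction to the generic fibre is a positive multiple of $L$. Let $\Phi$ be a fibre of $\pi$, and let $X_n\subset\mathscr X$ be the closure of the section $nP$.

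An adelic line bundle is dominated by any model twisted by a large multiple of the boundary. So there are extensions $\mathscr L$ of $L$ to $\mathscr X$ and $\mathscr M$ of $M$ to $\bar S$ that dominate the geometric parts of $\bar L$ and $\bar M$. We fix them.

\begin{prop}\label{prop:count}
Assume $\deg M>0$. There is $c_0>0$ with the following property. Let $B\geq1$ be an integer and let $\kappa>0$. For every large $a$, at least $\exp(c_0\kappa Ba^{g+2})$ sections $F\in H^0(A,a(L+BM))$ satisfy the following conditions:
\begin{itemize}
\item $\norm F_w\leq1$ at all finite places $w$;
\item $\norm F_w\leq \exp(\kappa a)$ at all archimedean places $w$;
\item $F$ extends to a section of $a(\mathscr L+B\pi^*\mathscr M)$ on $\mathscr X$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\bar D$ be $\bar L+B\bar M$ with its archimedean metrics multiplied by $\exp(-\kappa)$. It is a sum of three nef classes, so all terms in the expansion of its top self-intersection are non-negative. Keeping one of them gives
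\[ \bar D^{g+2}\geq (g+2)(g+1)\,\kappa B\,d_L\deg M. \]
Apply the Hilbert--Samuel formula. The sections that it counts are in particular effective for the geometric part of $a\bar D$, which gives the last condition.
\end{proof}

\subsection{A Liouville inequality}
Let $A_0$ be an abelian variety of dimension $g$ over a number field, with semistable reduction. Let $L_0$ be a symmetric ample rigidified line bundle on $A_0$, with its canonical metrics. For a finite place $w$, let $A_{0,w}^+$ be the open unit polydisc of points that reduce to the origin of the N\'eron model.

\begin{prop}\label{prop:liouville}
Let $\bar N$ be an adelically normed line of normalized degree $h(\bar N)$. Let $F\in H^0(A_0,aL_0)\otimes N$ vanish to order exactly $m\geq0$ at a rational point $x$. Define $\norm F_{w,x}$ as the supremum of $\norm F_w$ on $x+A_{0,w}^+$ if $w$ is finite, and on all of $A_0(\C)$ if $w$ is archimedean. Then
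\[ 0\leq a\hat h(x)+h(\bar N)+\sum_w n_w\log\norm F_{w,x}
   +m\Big(C_0+\frac12\log\frac am\Big). \]
The last term is $0$ if $m=0$. The constant $C_0\geq1$ depends only on $g$, on the degree of $L_0$, and on an upper bound for the stable Faltings height of $A_0$.
\end{prop}
\begin{proof}
Give the cotangent space $\mathfrak t^\vee$ its N\'eron lattice and the hermitian metrics defined by $L_0$. We use two estimates that go back to Bost; see \cite{graftieaux,gaudron}. First, the maximal slope $\hat\mu_{\max}(\mathfrak t^\vee)$ is bounded above in terms of the three quantities in the statement. Second,
\[ \hat\mu_{\max}(\Sym^m\mathfrak t^\vee)\leq m\big(\hat\mu_{\max}(\mathfrak t^\vee)+2g\log g\big). \]
The leading term $f_m$ of $F$ at $x$ is a non-zero vector of $\Sym^m\mathfrak t^\vee\otimes x^*(aL_0)\otimes N$. Therefore
\[ -\sum_w n_w\log\norm{f_m}_w\leq\hat\mu_{\max}(\Sym^m\mathfrak t^\vee)+a\hat h(x)+h(\bar N). \]

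At a finite place, $L_0$ has a generator of constant norm on $x+A_{0,w}^+$. This follows from the description of the canonical metric by Raynaud's uniformization \cite{bl,gubler10}. Cauchy's inequality on the unit polydisc then gives $\norm{f_m}_w\leq\norm F_{w,x}$.

At an archimedean place, $\norm{F(x+z)}=|f(z)|\exp(-\pi a|z|^2/2)$ for an entire function $f$. For $m>0$, apply Cauchy's inequality on the sphere $|z|^2=m/(\pi a)$. It bounds $f_m$ on the unit sphere by $(\mathrm e\pi a/m)^{m/2}\norm F_{w,x}$. The hermitian norm of $f_m$ is at most $g^{m/2}$ times this bound. The case $m=0$ is immediate.
\end{proof}

\section{The canonical measure at a finite place}\label{sect:measure}

Fix a finite place $v$ above the prime $p$. Put $\val=-\log_p|\cdot|_v$, so that $\val(\bar K_v^\times)=\Q$.

\subsection{Reductions}\label{ss:red}
The following operations affect neither the degeneracy of $P$, nor its being generating, nor the conclusion of the theorem:
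\begin{itemize}
\item enlarging $K$ and choosing a place above $v$;
\item removing finitely many points from $S$, or making a finite base change $S'\to S$;
\item applying an isogeny, and in particular replacing $P$ by a non-zero multiple;
\item changing $L$.
\end{itemize}
Indeed, the measure on a cover pushes forward to a multiple of $\mu_v$. If $L'$ is another choice of line bundle, then $kL-L'$ and $kL'-L$ are ample for large $k$. The two heights are therefore comparable, and so are the two measures.

We may thus assume that $A$ is principally polarized and that $L$ is the pull-back of the Poincar\'e bundle along the graph of the polarization.

By Gabber's lemma \cite{deligne} and semistable reduction for curves, we may also assume that $\bar S$ has a split semistable model $\mathscr S$ over $\mathscr O_{K_v}$ with two properties. The points of $\bar S\setminus S$ extend to disjoint sections of the smooth locus, and $A$ extends to a semi-abelian scheme $\mathscr G$ over $\mathscr S$. Then $S_v^\bad$ consists of the points at whose reduction $\mathscr G$ has positive toric rank.

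The space $S_v^\an$ is the disjoint union of finitely many \emph{vertices}, one for each component of the special fibre, and of the \emph{tubes} of the closed points. After an unramified extension, each tube is an open disc, an open annulus or a punctured open disc. We count punctured discs among the annuli.

\subsection{Uniformization over a tube}\label{ss:unif}
Let $U$ be the tube of a closed point at which $\mathscr G$ has toric rank $r$. Enlarge $K$ so that the point is rational and the torus is split.

We recall the uniformization of Mumford, Raynaud and Faltings--Chai (\cite[Chapters II and III]{fc}; see \cite{bl,gubler10} for the fibres and their metrics). Over the complete local ring of $\mathscr S$ at the point, there is an extension
\[ 1\to\gm^r\to E\to A'\to0 \]
of a principally polarized abelian scheme $A'$. There are also periods $q_1,\dots,q_r\in E(U)$ such that $A^\an|_U=E^\an|_U/\Z^r$. The quotient map is a topological covering. Since $U$ is contractible, $P$ lifts to a section $\tilde P\in E(U)$.

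The map $\val$ on $\gm^r$ extends to a continuous fibrewise homomorphism $\trop:E^\an|_U\to\R^r$. Its kernel maps isomorphically onto the set of integral points of $\mathscr G$. The matrix $\tau$ with columns $\trop(q_i)$ is symmetric and positive definite.

The pull-back of $L$ to $E$ comes from a line bundle on $A'$, so it carries a model metric $\norm\cdot_0$. The canonical metric is given by
\begin{equation}\label{eq:metric}
\val\norm\cdot=\val\norm\cdot_0+\beta^{\mathsf t}\tau\beta,
\qquad\text{where }\beta=\tau^{-1}\trop .
\end{equation}
The map $\beta$ induces a fibrewise homomorphism $A^\an|_U\to\R^r/\Z^r$. It is the non-archimedean analogue of the Betti map. We put $\beta_P=\beta\circ\tilde P$.

\begin{lemm}\label{lemm:tube}
Every section of $A'$ over $U$ has constant reduction. If $U$ is a disc, then $\mu_v(U)=0$.

Suppose that $U$ is an annulus with coordinate $t$, and put $y=\val t$. Then $\tau$ and $\trop\tilde P$ are affine functions of $y$ with rational coefficients. In particular $\beta_P\in\Q(y)^r$. The restriction of $\mu_v$ to $U$ is the measure $\phi''(y)\,dy$ on the skeleton, where
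\begin{equation}\label{eq:density}
\phi=\beta_P^{\mathsf t}\tau\beta_P,\qquad
\phi''=2\,(\beta_P')^{\mathsf t}\,\tau\,\beta_P' .
\end{equation}
\end{lemm}
\begin{proof}
Over a closed subdisc or subannulus, a section of $A'$ extends to some semistable formal model, after a finite extension of $K_v$. The special fibre of this model is connected and its components are rational curves. Its map to the closed fibre of $A'$, which is an abelian variety, is therefore constant.

It follows that the pull-back of a line bundle on $A'$ by such a section has a generator of norm $1$ for the model metric. Hence the coordinates of $\trop q_i$ and of $\trop\tilde P$ are valuations of invertible functions on $U$. Such a valuation is constant on a disc. On an annulus it has the form $c+ky$ with $c\in\Q$ and $k\in\Z$.

By \eqref{eq:metric}, $M$ has a generator on $U$ whose norm has valuation $\phi$. So its curvature is $0$ on a disc and $\phi''(y)\,dy$ on an annulus \cite{cld}. Finally, put $z=\trop\tilde P=\tau\beta_P$. Then $\phi'=2(z')^{\mathsf t}\beta_P-\beta_P^{\mathsf t}\tau'\beta_P$. Since $z'$ and $\tau'$ are constant,
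\[ \phi''=2(z'-\tau'\beta_P)^{\mathsf t}\beta_P'=2(\tau\beta_P')^{\mathsf t}\beta_P'. \qedhere\]
\end{proof}

The next proposition follows at once.

\begin{prop}\label{prop:cases}
After the reductions of~\ref{ss:red}, $P$ is degenerate at $v$ if and only if one of the following holds:
\begin{enumerate}
\item[(i)] $\mu_v$ has an atom at a vertex of positive toric rank;
\item[(ii)] $\beta_P$ is non-constant on some annulus of toric rank $0<r<g$;
\item[(iii)] $\beta_P$ is non-constant on some annulus of toric rank $r=g$.
\end{enumerate}
Otherwise $\mu_v$ is a finite sum of point masses at vertices of good reduction.
\end{prop}

\section{Two criteria and an example}\label{sect:example}

\begin{proof}[Proof that \textup{a)} implies \textup{b)}]
The reductions of~\ref{ss:red} preserve the hypothesis of b). Indeed, a semi-abelian extension is unique, and an isogeny induces an isogeny of the fibres at $s_0$. Let $U$ be the punctured disc around $s_0$.

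Suppose that $\beta_P$ is constant on $U$; this includes the case $r=0$. Its value is then rational. So for some $N\geq1$, all the multiples of $NP$ take values on $U$ in the set of integral points of $\mathscr G$. This set is compact, hence closed, in $(\mathscr G_{K_v})^\an$. By continuity it contains all the multiples of $NP(s_0)$. The multiples of $P(s_0)$ are then relatively compact, contrary to the hypothesis.

Thus $\beta_P$ is not constant, and $P$ is degenerate at $v$.
\end{proof}

\begin{proof}[Proof that \textup{a)} implies \textup{c)}]
Every closed point of the special fibre of $\mathscr S$ is the reduction of a point of $S(\bar K_v)$. So $\mathscr G$ has positive toric rank along the whole special fibre, and $S_v^\bad=S_v^\an$. If $\deg M>0$, then $P$ is degenerate at $v$.

If $\deg M=0$, the theorem of Lang and N\'eron shows that a non-zero multiple of $P$ comes from a point of the constant part of $A$. This point is not torsion, so $\hat h(P(s))$ is a positive constant.
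\end{proof}

\subsection{A hyperelliptic pencil}
Let $g\geq2$. Let $u_1,\dots,u_g$ be multiplicatively independent algebraic numbers, not all units; distinct primes will do. Put $a_i=(1-u_i)/(1+u_i)$ and $f(x)=\prod_i(x-a_i^2)$. Consider the curves
\[ C_s:\quad y^2=xf(x)^2+s(x-1) \]
of genus $g$, and the section $P(s)=[(1,f(1))]-[\infty]$ of their Jacobian.

The curve $C_0$ is irreducible with $g$ nodes. It is parametrized by $x=\xi^2$, $y=\xi f(\xi^2)$, with $\xi=a_i$ glued to $\xi=-a_i$. Hence $\Pic^0(C_0)=\gm^g$, and the coordinates of $P(0)$ are $(1-a_i)/(1+a_i)=u_i$.

The multiples of $P(0)$ are Zariski dense in $\gm^g$. So the closure of the multiples of $P$ has a fibre of dimension $g$. Since its components dominate the base, $P$ is generating. By item b), there is $\eps>0$ such that $\hat h(P(s))\geq\eps$ for all but finitely many $s\in\bar\Q$.

\section{Equidistribution of the multiples of a section}\label{sect:equi}

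We now begin the proof of a), which is by contradiction. In this section and in \S\,\ref{sect:total}, we assume that $P$ is generating and degenerate at $v$, so that $\deg M>0$. We also assume that there are distinct points $s_j\in S(\bar K)$ with
\[ \hat h(P(s_j))\longrightarrow0 . \]
By~\ref{ss:yz}, their Galois orbits converge to the probability measure $\mu=\mu_v/\deg M$.

\begin{prop}\label{prop:equi}
Let $\Xi$ be a finite set of torsion sections and let $N\geq1$. There are a probability measure $\nu$ on $A_v^\an$ and a sequence $(N_k)$ of multiples of $N$ such that $(N_kP+\xi)_*\mu$ converges vaguely to $\nu$ for every $\xi\in\Xi$.
\end{prop}
\begin{proof}
Let $\nu$ be the limit measure attached to $\bar L+\bar M$ in~\ref{ss:yz}. Choose proper closed subsets $Z_1\subset Z_2\subset\cdots$ of $A$ such that every proper closed subset lies in one of them. Since $NP$ is generating, there is a multiple $N_k$ of $N$ such that none of the sections $N_kP+\xi$ lies in $Z_k$.

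Fix $\xi$ and a continuous compactly supported function $f$ on $A_v^\an$. For $j$ large in terms of $k$, the point $x_k=(N_kP+\xi)(s_j)$ has three properties. It lies outside $Z_k$. Its height for $\bar L+\bar M$ is at most $1/k$. The mean of $f$ on its Galois orbit is within $1/k$ of $\int f\circ(N_kP+\xi)\,d\mu$.

The sequence $(x_k)$ is thus generic with heights tending to $0$, so these means tend to $\int f\,d\nu$.
\end{proof}

\begin{lemm}\label{lemm:thin}
Let $Z\subset S_v^\an$ be compact. Let $\Omega\subset\pi^{-1}(Z)$ be a closed set that contains the images of $Z$ under all the multiples of $NP$, for some $N\geq1$.

Assume that the following holds for every large prime $\ell$. For each point of $Z$ with values in an algebraically closed complete field, the points of the fibre that lie in $\Omega$ form a group with at most $\ell^{2g-1}$ elements killed by $\ell$.

Then $\mu(Z)=0$.
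\end{lemm}
\begin{proof}
Fix a large prime $\ell$. Make a finite \'etale base change after which $A[\ell]$ consists of $\ell^{2g}$ sections, and replace $Z$ and $\Omega$ by their preimages. This does not change $\mu(Z)$.

For $\xi\in A[\ell]$, the compact set $\Omega+\xi$ has mass at least $\mu(Z)$ for each of the measures $(N_kP+\xi)_*\mu$. By Proposition~\ref{prop:equi}, $\nu(\Omega+\xi)\geq\mu(Z)$. On the other hand, a point of $A_v^\an$ lies in at most $\ell^{2g-1}$ of the sets $\Omega+\xi$. Summing over $\xi$ gives $\ell^{2g}\mu(Z)\leq\ell^{2g-1}$. Now let $\ell\to\infty$.
\end{proof}

\begin{coro}\label{coro:partial}
Cases \textup{(i)} and \textup{(ii)} of Proposition~\ref{prop:cases} cannot occur.
\end{coro}
\begin{proof}
In case (i), let $Z$ be the vertex, $r$ its toric rank, and $\Omega$ the set of integral points of $\mathscr G$ above it. Over the discrete valuation ring of the vertex, $\mathscr G$ is the identity component of the N\'eron model. So a multiple of $P$ lies in $\Omega$. For $\ell\neq p$, the group $\Omega$ has $\ell^{2g-r}$ points killed by $\ell$. As $r\geq1$, this contradicts Lemma~\ref{lemm:thin}.

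In case (ii), let $Z\subset U$ be a closed subannulus with $\mu(Z)>0$. Let $b_0,\dots,b_r\in A'(U)$ be the images of $\tilde P,q_1,\dots,q_r$. For $\rho<1$, let $A'(\rho)$ be the closed ball of radius $\rho$ in the formal group of $A'$. It is a subgroup without prime-to-$p$ torsion.

By Lemma~\ref{lemm:tube}, each $b_i$ reduces to a single point of an abelian variety over a finite field. Since $Z$ is compact, there are $n\geq1$ and $\rho<1$ such that all the $nb_i$ lie in $A'(\rho)$ over $Z$. So the fibrewise subgroup $\Gamma$ generated over $Z$ by $A'(\rho)$ and the $b_i$ is a finite union of translates of $A'(\rho)$. It is closed, and it has no $\ell$-torsion if $\ell\nmid pn$.

The preimage $\tilde\Gamma$ of $\Gamma$ in $E$ contains $\tilde P$ and the periods, and it has $\ell^r$ points killed by $\ell$ in each geometric fibre. Hence $\Omega=\tilde\Gamma/\Z^r$ is closed, contains all the multiples of $P$, and has at most $\ell^{2r}\leq\ell^{2g-2}$ points killed by $\ell$. This again contradicts Lemma~\ref{lemm:thin}.
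\end{proof}

\section{A zero estimate with heights}\label{sect:zero}

This section is purely geometric. We work over $\bar\Q$ with the notation of~\ref{ss:model}, and we assume only that $P$ is generating and $\deg M>0$. Implied constants depend only on $\mathscr X$, $H$, $\mathscr L$, $\mathscr M$ and $P$.

\begin{theo}\label{theo:zero}
Let $e,B,R\geq1$ be integers. Suppose that a non-zero section of $e(H+B\Phi)$ vanishes on $X_1,\dots,X_R$. Then
\[ R^3\ll Be^g+e^{3g-2}. \]
\end{theo}

The classical zero estimate on the generic fibre gives $R^3\ll e^{3g}$. What we shall use is the saving of $e^2$ when $B$ is small.

\begin{proof}
Let $k=\bar\Q(S)$, let $A_k$ be the generic fibre, and let $L_1$ be the restriction of $H$ to it. Write $\hat h_1$ for the N\'eron--Tate height of $L_1$ over $k$. Let $\sigma\in H^0(A_k,eL_1)$ be the given section.

\medskip\noindent\emph{First step: isolating the points $nP$.}
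Put $J=(2e)^{g-1}(L_1^g)$ and
\[ W_j=\{x\in A_k(\bar k)\ ;\ \sigma(x+iP)=0\text{ for }0\leq i\leq jJ\}. \]
Fix a basis $(\theta_l)$ of $H^0(A_k,L_1)$. By the theorem of the square, the products
\[ \sigma_{i,l}(x)=\sigma(x+iP)\,\theta_l(x-iP)^e \]
are sections of $2eL_1$, defined up to a scalar. Those with $0\leq i\leq jJ$ cut out $W_j$. By B\'ezout's theorem, if $\dim W_j\geq1$, then $W_j$ has at most $J$ components of maximal dimension.

Suppose that $W_{j+1}$ has a component $Y$ of dimension $\dim W_j\geq1$. Then $Y,Y+P,\dots,Y+JP$ are all components of $W_j$ of maximal dimension, so two of them coincide. Thus $Y$ is stable under a non-zero multiple of $P$. This is impossible, because $P$ is generating and $Y\neq A_k$.

The dimension therefore drops at each step as long as it is positive, and $W=W_{g-1}$ is finite. If $R\leq2gJ$, the theorem is clear. Otherwise $W$ contains $nP$ for $1\leq n\leq R/2$.

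\medskip\noindent\emph{Second step: the heights of the equations.}
For a non-zero section $\vartheta$ of $dL_1$, put $h(\vartheta)=\sum_w\log\sup\norm\vartheta_w$. Here $w$ runs through the closed points of $\bar S$ and the metrics are the canonical ones. They differ from the model metrics of $(\mathscr X,H)$ by bounded amounts, and at finitely many places only.

This has two consequences. First, $h(\sigma)\ll eB$. Second, every $\vartheta$ extends to a section of $dH+\pi^*\mathfrak d$ for some divisor $\mathfrak d$ on $\bar S$ of degree at most $h(\vartheta)+O(d)$.

For $Q\in A(k)$, the isomorphism $t_Q^*L_1+t_{-Q}^*L_1\simeq2L_1+2Q^*L_1$ is an isometry for the canonical metrics; compare \cite[\S2]{acl}. So for $0\leq i\leq(g-1)J$,
\[ h(\sigma_{i,l})\leq h(\sigma)+e\,h(\theta_l)+2e\,i^2\hat h_1(P)\ll e(B+J^2). \]
By Riemann--Roch on $\bar S$, we can rescale the $\sigma_{i,l}$ by elements of $k^\times$ so that they all become global sections of one divisor
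\[ D=2eH+b\Phi,\qquad 0\leq b\ll e(B+J^2). \]

\medskip\noindent\emph{Third step: B\'ezout's theorem on $\mathscr X$.}
On the generic fibre, the common zeros of the $\sigma_{i,l}$ form the finite set $W$. So $g$ general $\bar\Q$-linear combinations $\vartheta_1,\dots,\vartheta_g$ of them intersect properly there.

Put $Y_0=\mathscr X$. Let $Y_j$ be the part of the cycle $Y_{j-1}\cdot\divi\vartheta_j$ that dominates $\bar S$. Since $D$ and $H$ are nef,
\[ Y_j\cdot D^{g-j}\cdot H\leq Y_{j-1}\cdot D^{g-j+1}\cdot H. \]
The effective $1$-cycle $Y_g$ contains $X_n$ for $1\leq n\leq R/2$. Moreover $H\cdot X_n=n^2\hat h_1(P)+O(1)$ is positive, hence $\gg n^2$. Therefore
\[ R^3\ll Y_g\cdot H\leq D^g\cdot H\ll e^g+e^{g-1}b\ll Be^g+e^{3g-2}. \qedhere\]
\end{proof}

Multiplicities can be traded for degree by the method of Bombieri and Skoda. We use it in the language of multiplier ideals.

\begin{coro}\label{coro:zero}
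Let $0<\gamma\leq1$. Suppose that a non-zero section of $a(\mathscr L+B\pi^*\mathscr M)$ vanishes to order at least $\gamma a$ along $X_1,\dots,X_R$. Then
\[ R^3\ll B\gamma^{-g}+\gamma^{-(3g-2)}. \]
\end{coro}
\begin{proof}
Let $\Delta$ be the divisor of the section, multiplied by $g/\lceil\gamma a\rceil$. It has multiplicity at least $g$ along each curve $X_n$, and these curves have codimension $g$. So the multiplier ideal $\mathscr J(\Delta)$ vanishes on them \cite[Example 9.3.5]{laz}.

There is an integer $e_1\ll\gamma^{-1}$ such that $e_1(H+B\Phi)-\Delta$ is ample. By Nadel's vanishing theorem, in the form of \cite[Proposition 9.4.26]{laz}, the sheaf
\[ \mathscr O\big(K_{\mathscr X}+e_1(H+B\Phi)+(g+1)H\big)\otimes\mathscr J(\Delta) \]
is globally generated. Take a non-zero section of it. Multiply it by a fixed non-zero section of $cH-K_{\mathscr X}$, for a fixed large $c$, and by a power of the equation of $\Phi$. This gives a section of $e(H+B\Phi)$ with $e\ll\gamma^{-1}$, to which Theorem~\ref{theo:zero} applies.
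\end{proof}

\section{Proof of the theorem in the totally degenerate case}\label{sect:total}

We return to the assumptions of \S\,\ref{sect:equi}. By Proposition~\ref{prop:cases} and Corollary~\ref{coro:partial}, there is an annulus $U$ with $E=\gm^g$ on which $\beta_P$ is not constant.

\subsection{A rational osculating hyperplane}
Choose a rational point $y_0$ of the skeleton of $U$ with $\beta_P'(y_0)\neq0$. By Lemma~\ref{lemm:tube}, all the derivatives of $\beta_P$ at $y_0$ lie in $\Q^g$. So there is a non-zero $\lambda\in\Z^g$ such that
\[ \lambda\cdot\beta_P^{(k)}(y_0)=0\qquad\text{for }1\leq k\leq g-1. \]
After replacing $P$ by a multiple, we also have $\lambda\cdot\beta_P(y_0)\in\Z$.

Write $\dist\cdot$ for the distance to the nearest integer. By Taylor's formula and \eqref{eq:density}, there are an interval $I=[y_0-\delta_0,y_0+\delta_0]$ in the skeleton and constants $0<c_1\leq1\leq C_1$ such that, on $I$,
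\begin{equation}\label{eq:osc}
\dist{\lambda\cdot\beta_P(y)}\leq C_1|y-y_0|^g,\qquad
c_1\leq\phi''(y)\leq C_1,\qquad \tau(y)\geq c_1\,\mathrm{Id}.
\end{equation}
We may take $\delta_0\leq1$. For $0<\eta\leq1/4$ and $0<\delta\leq\delta_0/2$, put
\[ \Omega(\eta,\delta)=\{x\in A^\an|_U\ ;\ \dist{\lambda\cdot\beta(x)}\leq\eta,\ |y-y_0|\leq\delta\},
\qquad B=\lceil\delta^{-2}\rceil . \]
The constants $c_2,C_2,c_3,C_3$ below do not depend on $\eta$, $\delta$ or $a$.

The next lemma measures the cost of making a section small on $\Omega(\eta,\delta)$.

\begin{lemm}\label{lemm:index}
There are $c_2,C_2>0$ such that the following holds for all $a$ large in terms of $\eta$ and $\delta$. Let $\Lambda$ be the group of sections of $a(L+BM)$ on $A^\an|_U$ whose norm is everywhere at most $1$. Then $\Lambda$ has a subgroup $\Lambda'$ such that
\[ \log[\Lambda:\Lambda']\leq C_2\,\eta^3\delta Ba^{g+2}, \]
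and every $F\in\Lambda'$ satisfies $\val\norm F\geq c_2\eta^2a$ on $\Omega(\eta,\delta)$.
\end{lemm}
\begin{proof}
Pull $F$ back to $\gm^g\times U$ and expand it as $\sum c_{\alpha,j}u^\alpha t^j$, with $\alpha\in\Z^g$, $j\in\Z$ and $c_{\alpha,j}\in K_v$. Recall that $\val u=\tau\beta$. By \eqref{eq:metric}, the norm of the monomial $u^\alpha t^j$ at a point with coordinates $(\beta,y)$ has valuation
\begin{align*}
V_{\alpha,j}(\beta,y)
&=\alpha^{\mathsf t}\tau(y)\beta+jy+a\beta^{\mathsf t}\tau(y)\beta+aB\phi(y)\\
&=a\Big(\beta+\frac\alpha{2a}\Big)^{\!\mathsf t}\tau(y)\Big(\beta+\frac\alpha{2a}\Big)+\psi_{\alpha,j}(y),
\end{align*}
where
\[ \psi_{\alpha,j}(y)=jy-\frac{\alpha^{\mathsf t}\tau(y)\alpha}{4a}+aB\phi(y). \]
Since $\tau$ is affine, $\psi_{\alpha,j}''=aB\phi''$.

Let $\omega_{\alpha,j}$ be the minimum of $\psi_{\alpha,j}$ on $I$. It is also the minimum of $V_{\alpha,j}$ on $\R^g\times I$. Evaluating $F\in\Lambda$ at the monomial points of $\gm^g\times U$ shows that
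\[ \val c_{\alpha,j}+\omega_{\alpha,j}\geq0\qquad\text{for all }(\alpha,j). \]

Call $(\alpha,j)$ \emph{critical} if
\[ |\alpha|_\infty\leq4a,\qquad
\dist{\lambda\cdot\alpha/2a}\leq2\eta,\qquad
|\psi_{\alpha,j}'(y_0)|\leq(2C_1+1)aB\delta . \]
Put $c_2=c_1/|\lambda|^2$, where $|\cdot|$ is the euclidean norm. Consider a point of $\Omega(\eta,\delta)$, lifted so that $\beta\in[0,1]^g$. We claim that at this point
\begin{equation}\label{eq:noncrit}
V_{\alpha,j}(\beta,y)-\omega_{\alpha,j}\geq c_2\eta^2a
\qquad\text{if $(\alpha,j)$ is not critical.}
\end{equation}
If one of the first two conditions fails, then $|\beta+\alpha/2a|\geq\eta/|\lambda|$, and the quadratic term alone gives \eqref{eq:noncrit}.

If the third condition fails, then $\psi_{\alpha,j}'$ has constant sign on $[y_0-2\delta,y_0+2\delta]$ and absolute value at least $aB\delta$ there. For $|y-y_0|\leq\delta$ this gives
\[ \psi_{\alpha,j}(y)-\omega_{\alpha,j}\geq aB\delta^2\geq a, \]
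and \eqref{eq:noncrit} follows again.

Define $\Lambda'$ by requiring $\val c_{\alpha,j}+\omega_{\alpha,j}\geq c_2\eta^2a$ for every critical pair. By \eqref{eq:noncrit} and the ultrametric inequality, the elements of $\Lambda'$ satisfy the stated bound on $\Omega(\eta,\delta)$.

For large $a$, the critical pairs involve $O(\eta a^g)$ vectors $\alpha$. For each of them there are $O(aB\delta)$ values of $j$, because $\psi_{\alpha,j}'(y_0)-j$ does not depend on $j$. Each critical pair imposes a condition of index at most $p^{[K_v:\Q_p](c_2\eta^2a+1)}$. The bound on the index follows.
\end{proof}

The cost in Lemma~\ref{lemm:index} is of order $\eta^3\delta$. We now show that the gain along each of the first $R\asymp\delta^{-g}$ multiples of $P$ is of order $\eta^2\delta$.

\begin{prop}\label{prop:aux}
There is $c>0$ with the following property. Let $\delta>0$ be small enough, and put $B=\lceil\delta^{-2}\rceil$ and $R=\lfloor c\delta^{-g}\rfloor$. For every large $a$, some non-zero section of $a(\mathscr L+B\pi^*\mathscr M)$ vanishes along $X_1,\dots,X_R$ to order at least $a\delta/(\log\delta)^2$.
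\end{prop}
\begin{proof}
Put $C_3=2C_2/c_0$, and apply Proposition~\ref{prop:count} with $\kappa=C_3\eta^3\delta$. It provides more than $[\Lambda:\Lambda']$ sections, so two of them are congruent modulo $\Lambda'$. Their difference $F$ is a non-zero section of $a(\mathscr L+B\pi^*\mathscr M)$, defined over $K$ on $A$, such that:
\begin{itemize}
\item $\norm F_w\leq2\exp(\kappa a)$ at the archimedean places;
\item $\norm F_w\leq1$ at the finite places;
\item $\val\norm F_v\geq c_2\eta^2a$ on $\Omega(\eta,\delta)$.
\end{itemize}

Let $1\leq n\leq\eta/(C_1\delta^g)$, and let $U_\delta\subset U$ be the open annulus $|y-y_0|<\delta$. By \eqref{eq:osc}, $nP(s)$ lies in $\Omega(\eta,\delta)$ for every $s\in U_\delta(\bar K_v)$. So does the whole polydisc $nP(s)+A_{s,v}^+$, since $\beta$ is constant on it.

Let $m$ be the order of $F$ along $X_n$. For all but finitely many $j$, the restriction of $F$ to $A_{s_j}$ has order exactly $m$ at $nP(s_j)$.

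Since $\deg M>0$, Silverman's theorem \cite{silverman} shows that the $s_j$ have bounded Weil height. So the $A_{s_j}$ have bounded Faltings height. We can therefore apply Proposition~\ref{prop:liouville} to these fibres, over fields where they are semistable, with one constant $C_0$. We take for $\bar N$ the fibre of $aB\bar M$ at $s_j$.

Let $\rho_j$ be the proportion of the conjugates of $s_j$ over $K$ that lie in $U_\delta$. We obtain
\begin{multline*}
0\leq a(n^2+B)\,\hat h(P(s_j))+\log2+C_3\eta^3\delta a\\
-n_v(\log p)\,\rho_j\,c_2\eta^2a+m\Big(C_0+\frac12\log\frac am\Big).
\end{multline*}
By equidistribution and \eqref{eq:osc},
\[ \liminf_j\rho_j\geq\mu(U_\delta)\geq 2c_1\delta/\deg M. \]
Let $j\to\infty$ with all other parameters fixed. For some $c_3>0$ we get
\[ \frac ma\Big(C_0+\frac12\log\frac am\Big)\geq(c_3\eta^2-C_3\eta^3)\,\delta-\frac{\log2}a . \]

Now fix $\eta=\min(1/4,\,c_3/2C_3)$ and put $c=\eta/C_1$. For large $a$, the right-hand side is at least $c_3\eta^2\delta/4$.

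The function $x\mapsto x\big(C_0+\frac12\log\frac1x\big)$ is increasing on $[0,1]$. Its value at $\delta/(\log\delta)^2$ is $o(\delta)$ as $\delta\to0$. Hence $m/a\geq\delta/(\log\delta)^2$ as soon as $\delta$ is below a threshold that does not depend on $n$ or $a$.
\end{proof}

\begin{proof}[End of the proof of the theorem]
Apply Corollary~\ref{coro:zero} to the section of Proposition~\ref{prop:aux}, with $\gamma=\delta/(\log\delta)^2$. For all small $\delta$ this gives
\[ \delta^{-3g}\ll\big(\delta^{-(g+2)}+\delta^{-(3g-2)}\big)\,|\log\delta|^{6g}, \]
with an implied constant independent of $\delta$. Since $g\geq2$, we have $g+2\leq3g-2$. The inequality is therefore absurd as $\delta\to0$.

So the sequence $(s_j)$ of \S\,\ref{sect:equi} does not exist. This proves a), and with it b) and c).
\end{proof}

\begin{rema}
In this section, the hypothesis $g\geq2$ is used only in the last inequality. The place $v$ has to be finite in order for the osculating hyperplane to be rational. At an archimedean place, the Taylor coefficients of the Betti map have no reason to be rational. This is why the method does not reach nowhere degenerate sections.
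\end{rema}

\end{document}
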